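\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Spin waves at positive temperature in long-range quantum Heisenberg ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\parskip 0.1 truein
\parindent0ex

\begin{abstract}
We derive spin waves from the unitary dynamics of the quantum Heisenberg ferromagnet with couplings of order $|x|^{-d-\alpha}$, $0<\alpha<\min\{d,2\}$, for every spin and at every positive temperature with non-zero spontaneous magnetization $m$. On large scales the transverse spin field solves a fractional Schr\"odinger equation whose coefficient is exactly $m$, and a wave packet survives for an algebraically large number of periods. The equilibrium law of the field converges to a fractional Gaussian field with explicit covariance. No ergodic hypothesis on the dynamics is made.
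\end{abstract}

\section{Introduction}

We study the long-wavelength excitations of the quantum ferromagnet with formal Hamiltonian
\begin{align}\label{eq:H}
H=-\frac12\sum_{x\neq y}J(x-y)\,\bS_x\cdot\bS_y \qquad (x,y\in\Z^d),
\end{align}
where $d\geq1$ and $\bS_x=(S^1_x,S^2_x,S^3_x)$ is a spin of fixed size $s\in\{\frac12,1,\frac32,\dots\}$. The coupling $J:\Z^d\setminus\{0\}\to(0,\infty)$ is even and satisfies, for some $\kappa>0$,
\begin{align}\label{eq:J}
J(z)=|z|^{-d-\alpha}\big(1+O(|z|^{-\kappa})\big),\qquad 0<\alpha<\min\{d,2\}.
\end{align}
One example is the decay $|z|^{-3}$ in the plane.

Let $H_{L,h}$ be the Hamiltonian on the torus $\T_L=(\Z/L\Z)^d$ with couplings $J_{xy}=\sum_{n\in\Z^d}J(x-y+Ln)$, $x\ne y$, and with the additional term $-h\sum_xS^3_x$. We identify $\T_L$ with a cube centered at the origin. Given $0<\beta<\infty$, a \emph{plus state} $\omega$ is any weak$^*$ limit point of the Gibbs states of $H_{L,h}$, where first $L\to\infty$ and then $h\downarrow0$. It is invariant under translations and under spin rotations about the third axis. By convexity of the pressure $p(\beta,h)=\lim L^{-d}\log\Tr e^{-\beta H_{L,h}}$, see \cite{Sim93}, the number
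\[
m=m(\beta)=\omega(S^3_0)=\beta^{-1}\partial_h^+p(\beta,0)
\]
is the spontaneous magnetization. We write $\|X\|_2=\omega(X^*X)^{1/2}$ and denote by $\tau_t$ the infinite-volume Heisenberg dynamics of \eqref{eq:H}. The rescaled transverse fields are
\[
\Phi^a_\eps(f)=\eps^{\frac{d+\alpha}2}\sum_{x\in\Z^d}f(\eps x)S^a_x\quad(a=1,2),\qquad
\Psi_\eps(f)=\Phi^1_\eps(f)+i\Phi^2_\eps(f).
\]
The problem of spin waves at positive temperature is the following.

\hspace*{3ex}\begin{minipage}{0.85\textwidth}
Fix the spin and a temperature in the ordered phase. Show that, as $\eps\to0$, the field $\Psi_\eps$ obeys a closed linear equation under $\tau_t$. Determine this equation and the limit law of the field.
\end{minipage}

The difficulty is that thermal magnons have a fixed positive density and their interaction is not small. With $S^\pm_x=S^1_x\pm iS^2_x$, the equation of motion
\begin{align}\label{eq:motion}
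i\dot S^+_x=\sum_yJ(x-y)\big(S^+_xS^3_y-S^3_xS^+_y\big)
\end{align}
is not closed. We treat it as a L\'evy-type equation with the oscillating, operator-valued coefficient $S^3$.

The idea for doing so comes from Kassmann, Piatnitski and Zhizhina \cite{KPZ19}. They observed that for kernels of order $\alpha<2$ an energy estimate makes the short jumps negligible against a smooth test function. On the remaining jumps the coefficient can be replaced by its mean, and no corrector appears. Formally, the substitution $S^+_x=\mu_x\psi_x$ with $\mu=S^3$ frozen turns \eqref{eq:motion} into their product case, and their formula predicts the effective coefficient $m$. To justify this prediction we need substitutes for the energy estimate and for the compactness used in \cite{KPZ19}. They are provided by Lemma~\ref{lem:current} and Proposition~\ref{prop:apriori}.

The limit objects are built from
\[
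\cL f(x)=\mathrm{p.v.}\!\int\limits_{\R^d}\frac{f(x)-f(y)}{|x-y|^{d+\alpha}}\,dy .
\]
This operator has the symbol $c_0|k|^\alpha$, where $c_0=\int(1-\cos z_1)|z|^{-d-\alpha}dz$. By $\cS$ we denote the Schwartz space, and by $\cS_0$ the set of $f\in\cS$ whose Fourier transform $\hat f$ vanishes near the origin.

\emph{(I) Dynamics:} Waves of length $\eps^{-1}$ have periods of order $\eps^{-\alpha}$. Our main result describes them on this time scale and beyond.

\begin{theorem}\label{theo:dyn}
There are $\gamma,\eps_0>0$, depending only on $d,\alpha,\kappa$, with the following property. Let $m=m(\beta)>0$, let $\omega$ be a plus state, and let $f\in\cS_0$. Then there is a constant $C$ such that
\begin{align}\label{eq:dyn}
\big\|\tau_{t\eps^{-\alpha}}\big(\Psi_\eps(f)\big)-\Psi_\eps\big(e^{-itm\cL}f\big)\big\|_2\leq C\eps^\gamma(1+|t|)^{d+2}
\end{align}
for all $t\in\R$ and $0<\eps\leq\eps_0$.
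\end{theorem}

\emph{(II) Equilibrium fluctuations:} The next result shows, in particular, that $\|\Psi_\eps(f)\|_2$ has a positive limit for $f\neq0$. So \eqref{eq:dyn} bounds a relative error.

\begin{theorem}\label{theo:gauss}
Let $m=m(\beta)>0$ and let $\omega$ be a plus state. For real $f_1,f_2\in\cS$,
\begin{align}\label{eq:gauss}
\lim_{\eps\to0}\omega\big(e^{i\Phi^1_\eps(f_1)+i\Phi^2_\eps(f_2)}\big)
=\exp\Big(-\frac1{2\beta}\sum_{a=1,2}(f_a,\cL^{-1}f_a)_{L^2(\R^d)}\Big).
\end{align}
For $f\in\cS_0$ and $t\in\R$,
\begin{align}\label{eq:structure}
\lim_{\eps\to0}\omega\big(\Psi_\eps(f)^*\,\tau_{t\eps^{-\alpha}}(\Psi_\eps(f))\big)
=\frac2\beta\int\limits_{\R^d}\frac{e^{-itmc_0|k|^\alpha}}{c_0|k|^\alpha}\,|\hat f(k)|^2\frac{dk}{(2\pi)^d}.
\end{align}
\end{theorem}

\begin{remark*}
\begin{enumerate}
\item[(i)] By \eqref{eq:structure}, the rescaled dynamic structure factor concentrates on the single frequency $m(\beta)c_0|k|^\alpha$. By \eqref{eq:dyn}, a wave packet is undamped for $o(\eps^{-\gamma/(d+2)})$ periods. We do not claim that this exponent is optimal.
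\item[(ii)] The covariance in \eqref{eq:gauss} depends neither on $m$ nor on $s$.
\item[(iii)] For $d=1,2$ there is no spontaneous magnetization if $\alpha\geq d$, see \cite{Bru01}. In these dimensions the theorems therefore cover the whole ordered phase of all summable power-law ferromagnets.
\item[(iv)] The condition $\alpha<2$ is essential for our proof. We make no claim about nearest-neighbor couplings.
\end{enumerate}
\end{remark*}

The following auxiliary fact is included only to show that the hypothesis $m>0$ is not void.

\begin{proposition}\label{prop:order}
We have $m(\beta)\to s$ as $\beta\to\infty$.
\end{proposition}

We turn to earlier work. Spin waves go back to Bloch \cite{Blo30}, and their interaction was analyzed by Dyson \cite{Dys56}. Halperin and Hohenberg \cite{HH69} predicted on hydrodynamic grounds that long spin waves remain sharp throughout the ordered phase. Replacing $S^3$ by $m$ in \eqref{eq:motion} is the decoupling of Bogolyubov and Tyablikov \cite{BT59}, an uncontrolled approximation. The Green function method built on it was applied to \eqref{eq:H} by Nakano and Takahashi \cite{NT95}. Theorem~\ref{theo:dyn} shows that for this model the decoupling is exact at long wavelengths.

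Rigorous spin-wave theory has mostly been concerned with low temperature or large spin. The free energy as $\beta\to\infty$ is determined in \cite{CGS15} for $d=3$, and in \cite{Kli26} for planar models including long-range ones. Magnons are constructed as fluctuation operators in the limit of infinite spin in \cite{MV99}. Recent preprints prove low-temperature spontaneous magnetization for the nearest-neighbor model in $d\geq3$ \cite{Ope26a}. For $d=3$ they also prove Bloch's law \cite{Ope26b} and identify the limit law of the total magnetization \cite{Ope26c}. These results concern static, global quantities, and we do not use them. To our knowledge, magnon propagation at fixed spin and fixed positive temperature has not been derived before for a Heisenberg ferromagnet with summable couplings.

Infrared bounds for classical long-range models come from reflection positivity \cite{FILS78}, which is not available for the quantum ferromagnet. The use of homogenization to obtain Gaussian limits of lattice fields is due to Naddaf and Spencer \cite{NS97}. A relative of Remark (ii) is Garban's theorem \cite{Gar23} that the effective temperature of a long-range discrete Gaussian chain equals the bare one at high temperature. Several of our tools are classical: the Lee--Yang theory of Asano \cite{Asa70} and Suzuki and Fisher \cite{SF71}, Newman's moment inequality \cite{New75}, the diamagnetic inequality \cite{BFS79}, and the comparison of Duhamel and ordinary correlations \cite{FB69,DLS78}. We prove the versions that we need.

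Section~\ref{sec:torus} contains the finite-volume estimates and the proof of Proposition~\ref{prop:order}. Theorem~\ref{theo:dyn} is proved in Section~\ref{sec:dyn}, and Theorem~\ref{theo:gauss} in Section~\ref{sec:gauss}.

\section{The ferromagnet on a torus}\label{sec:torus}

In this section $H=H_{L,h}$ with $0<h\leq1$, and $\la\cdot\ra$ is its Gibbs state at an inverse temperature $\beta\geq\beta_0>0$. Constants $C$ may depend on $d,\alpha,s,J,\beta_0$, but not on $L,h,\beta$. We set
\[
\nu=\tfrac12(d-\alpha),\qquad \bar m=\la S^3_0\ra,\qquad G(x)=\la S^1_0S^1_x\ra,\qquad S^a(Q)=\sum_{x\in Q}S^a_x .
\]
The operator norm is $\|X\|_\infty$. We write $\|X\|_2=\la X^*X\ra^{1/2}$ and, for self-adjoint $X$, $\|X\|_4=\la X^4\ra^{1/4}$. For commuting self-adjoint operators we have $\|XY\|_2\leq\|X\|_4\|Y\|_4$.

\subsection{Auxiliary correlation inequalities}

\begin{lemma}\label{lem:corr}
For all sites $x,x_1,\dots,x_n$ and every $Q\subset\T_L$,
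\begin{enumerate}
\item[(a)] $\la S^1_{x_1}\cdots S^1_{x_n}\ra\geq0$,
\item[(b)] $\|S^1(Q)\|_4\leq3^{1/4}\|S^1(Q)\|_2$,
\item[(c)] $\la S^3_0S^3_x\ra-\bar m^2\leq CG(x)$,
\item[(d)] $\sum_xG(x)\leq\frac s2+\frac s{\beta h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize each spin on the symmetric subspace of $2s$ copies of $\mathbb C^2$, so that $\bS_x=\frac12\sum_j\boldsymbol\sigma_{x,j}$ with Pauli matrices $\boldsymbol\sigma_{x,j}$. Let $\Pi$ project onto the product of these subspaces. The Gibbs state has the density matrix $\rho=\Pi e^{-\beta H}/\Tr(\Pi e^{-\beta H})$. If $P$ is the transposition of two factors, then $\boldsymbol\sigma\cdot\boldsymbol\sigma'=2P-1$. Moreover, $\Pi=\lim_{t\to\infty}\exp(t\sum(P-1))$, where the sum runs over pairs of factors at the same site. By the Trotter formula, $\rho$ is thus a limit of positive multiples of products of operators $e^{tP}$ and $e^{t\sigma^3}$ with $t\geq0$. In the $\sigma^3$-basis these operators and the $S^1_x$ have non-negative entries. This proves (a).

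\emph{The Lee--Yang property.} Let $\mathcal C=\{v\in\mathbb C^2:(v,\sigma^1v)>0\}$. In the $\sigma^3$-basis, $\mathcal C$ consists of the non-zero multiples of $(1,z)$ with $\re z>0$. In the $\sigma^1$-basis it consists of those of $(1,\zeta)$ with $|\zeta|<1$. Call an operator $A$ on $(\mathbb C^2)^{\otimes n}$ \emph{stable} if $A=0$ or
\[
(v_1\otimes\dots\otimes v_n,\,A\,v_1'\otimes\dots\otimes v_n')\neq0\qquad\text{for all }v_j,v_j'\in\mathcal C .
\]
For $A\neq0$ this says that the polynomial $\sum A_{\sigma\sigma'}\zeta^\sigma\xi^{\sigma'}$, formed in the $\sigma^1$-basis with $\sigma,\sigma'\in\{0,1\}^n$, has no zero in the open unit polydisc. Tensor products of stable operators are stable. So are limits, by Hurwitz's theorem.

If $a+b\zeta+c\xi+e\zeta\xi$ has no zero in the open bidisc, then $a\ne0$ and $|e|\leq|a|$, as one sees by putting $\xi=\zeta$. Hence $a+e\zeta$ has no zero in the open disc. This is Asano's contraction. Contracting pairs of variables and letting the new variables tend to $1$, we find that products and partial traces of stable operators are stable.

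The identity is stable. So is $e^{t\sigma^3}$, because it preserves $\mathcal C$. For $e^{tP}=\cosh t+P\sinh t$ we have to check that
\[
(a_1+z_1)(a_2+z_2)\cosh t+(a_1+z_2)(a_2+z_1)\sinh t\neq0
\]
whenever $a_1,a_2,z_1,z_2$ have positive real parts. A zero would give $\phi(z_1)=-\phi(z_2)\tanh t$, where $\phi(z)=(a_1+z)/(a_2+z)$. This is impossible, since $\phi$ maps the right half-plane onto a disc or a point, that is, onto a convex set, and this set does not contain $0$. Therefore $\rho$ and all its reduced density matrices are stable.

\emph{Proof of (b).} Let $X=2S^1(Q)$. Take the reduced density matrix of $Q$, contract each $\zeta_j$ with $\xi_j$, and set all new variables equal to $e^{-2z}$. This gives $\la e^{zX}\ra\neq0$ for $\re z>0$. The function $\la e^{zX}\ra$ is of exponential type, and it is even by invariance under the rotation by $\pi$ about the third axis. Hadamard's theorem yields $\la e^{zX}\ra=\prod_j(1+z^2/t_j^2)$ with real $t_j$. Comparing the coefficients of $z^2$ and $z^4$ we get $\la X^4\ra\leq3\la X^2\ra^2$.

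\emph{Proof of (c).} For $x=0$ it suffices to note that $G(0)=\frac12\la s(s+1)-(S^3_0)^2\ra\geq s/2$. For $x\neq0$ consider the reduced density matrix of the factors $(0,1)$ and $(x,1)$ in the $\sigma^3$-basis. It commutes with the total $\sigma^3$. By translation invariance its diagonal has the form $(p_+,p,p,p_-)$. The only other non-zero entries are the two that connect $\uparrow\downarrow$ and $\downarrow\uparrow$. Their common value $r$ satisfies $0\leq r\leq p\leq\frac12$. Stability gives
\[
p_++2(p+r)z^2+p_-z^4\neq0\qquad\text{for }\re z>0 .
\]
As a polynomial in $z^2$ the left-hand side thus has only real roots, so $p_+p_-\leq(p+r)^2$. This is the usual way to extract correlation inequalities from stability, cf.\ \cite{BBL09}. Since $\Pi\sigma^a_{x,1}\Pi=s^{-1}S^a_x\Pi$, we have $G(x)=2s^2r$ and
\[
\la S^3_0S^3_x\ra-\bar m^2=4s^2(p_+p_--p^2)\leq4s^2(2pr+r^2)\leq3G(x).
\]

\emph{Proof of (d).} For $M^\pm=\sum_xS^\pm_x$ we have $[H,M^-]=hM^-$. Hence $\la M^-M^+\ra=e^{-\beta h}\la M^+M^-\ra$. Together with $\la[M^+,M^-]\ra=2L^d\bar m$ this yields $\sum_xG(x)=\frac{\bar m}2\coth\frac{\beta h}2$. Now use $\coth u\leq1+1/u$.
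\end{proof}

\subsection{Spin currents}

For a real antisymmetric kernel $K$ we define the self-adjoint operator
\[
I[K]=\sum_{x\neq y}K_{xy}S^1_xS^3_y=\frac12\sum_{x\neq y}K_{xy}\big(S^1_xS^3_y-S^3_xS^1_y\big).
\]
The next bound plays the role of the energy estimate.

\begin{lemma}\label{lem:current}
We have $\|I[K]\|_2^2\leq C\sum_{x\neq y}K_{xy}^2/J_{xy}$.
\end{lemma}

In the proof we use an orthonormal eigenbasis of $H$, with eigenvalues $E_j$ and Gibbs weights $p_j$. The logarithmic mean $\Lambda_{jk}=\int_0^1p_j^up_k^{1-u}du$ satisfies
\begin{align}\label{eq:logmean}
\min\{p_j,p_k\}\leq\Lambda_{jk}\leq\tfrac12(p_j+p_k),\qquad p_j-p_k=\beta\Lambda_{jk}(E_k-E_j).
\end{align}

\begin{proof}
Put $I=I[K]$, $\Sigma=\sum K_{xy}^2/J_{xy}$ and $b=\sum_{j,k}\Lambda_{jk}|I_{jk}|^2$. With $T^\pm_x=S^3_x\pm iS^1_x$ define the self-adjoint operator
\[
H(t)=-\frac12\sum_{x\neq y}J_{xy}\big(S^2_xS^2_y+e^{-itK_{xy}/J_{xy}}\,T^+_xT^-_y\big)-\frac h2\sum_x(T^+_x+T^-_x).
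\]
Then $H(0)=H$ and
\[
H(t)=H-tI+\frac{t^2}4\sum_{x\neq y}\frac{K_{xy}^2}{J_{xy}}\big(S^1_xS^1_y+S^3_xS^3_y\big)+O(t^3).
\]
In the standard eigenbasis of the second spin components, the $T^\pm_x$ are ladder operators with non-negative entries. In this basis $-H(t)$ and $-H$ have the same diagonal, and the other entries of $-H(t)$ are dominated in modulus by those of $-H$. After adding a constant that makes the diagonal non-negative, we can compare the exponential series term by term. We obtain $\Tr e^{-\beta H(t)}\leq\Tr e^{-\beta H}$. So the second derivative at $t=0$ is non-positive, which means
\begin{align}\label{eq:duhamel}
\beta b\leq\frac12\sum_{x\neq y}\frac{K_{xy}^2}{J_{xy}}\la S^1_xS^1_y+S^3_xS^3_y\ra\leq s^2\Sigma .
\end{align}
By \eqref{eq:logmean} and the Cauchy--Schwarz inequality,
\begin{align}\label{eq:falk}
\la I^2\ra\leq b+\frac12\sum_{j,k}|p_j-p_k||I_{jk}|^2\leq b+\frac12\big(\beta b\,\la[I,[H,I]]\ra\big)^{1/2}.
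\end{align}
Here we used $\la[I,[H,I]]\ra=\sum_{j,k}(p_j-p_k)(E_k-E_j)|I_{jk}|^2$.

It remains to bound the double commutator. Let $q_x=\sum_y|K_{xy}|$. Each term of $[H,I]$ comes from a bond $\{x,z\}$ of $I$ and either a bond $\{x,y\}$ of $H$ or the field at $x$. Only those bonds of $I$ that meet its support fail to commute with it. Hence
\[
\|[I,[H,I]]\|_\infty\leq C\sum_{x,y,z}J_{xy}|K_{xz}|(q_x+q_y+q_z)+Ch\sum_{x,z}|K_{xz}|(q_x+q_z).
\]
Since $\sum_yJ_{xy}\leq C$ and $2q_xq_y\leq q_x^2+q_y^2$, the right-hand side is at most $C\sum_xq_x^2$. Finally $q_x^2\leq C\sum_yK_{xy}^2/J_{xy}$, so it is at most $C\Sigma$. We insert this and \eqref{eq:duhamel} into \eqref{eq:falk}.
\end{proof}

\subsection{A priori estimates}

For a cube $Q$ of side $\ell$ let $u_Q=\ell^{-d}S^1(Q)$ and $w_Q=\ell^{-d}S^3(Q)$, and put $a(\ell)=\|u_Q\|_2$. Lemma~\ref{lem:corr} and the bound $\|w_Q-\bar m\|_\infty\leq2s$ give
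\begin{align}\label{eq:blocks}
\|u_Q\|_4\leq Ca(\ell),\qquad\|w_Q-\bar m\|_2\leq Ca(\ell),\qquad\|w_Q-\bar m\|_4\leq Ca(\ell)^{1/2}.
\end{align}
A cube of side $2\ell$ consists of $2^d$ cubes of side $\ell$, and $G\geq0$. Therefore
\begin{align}\label{eq:doubling}
a(\ell)\leq2^{d/2}a(2\ell).
\end{align}

\begin{proposition}\label{prop:apriori}
Assume $\bar m\geq m_0>0$ and $L\geq3h^{-1/\alpha}$. Then $a(\ell)\leq C'\ell^{-\nu}$ for all $\ell\in\{1,2,4,\dots\}$ with $\ell\leq L$. The constant $C'$ depends only on $d,\alpha,s,J,\beta_0,m_0$.
\end{proposition}

\begin{proof}
If $\ell\geq h^{-1/\alpha}$, then Lemma~\ref{lem:corr}(a),(d) gives
\[
a(\ell)^2\leq\ell^{-d}\sum_xG(x)\leq C_0^2\ell^{-2\nu}.
\]
Now let $\ell<h^{-1/\alpha}$. Choose disjoint adjacent cubes $A$ and $B$ of sides $\ell$ and $2\ell$. The operator $\xi=u_Aw_B-u_Bw_A$ equals $I[K]$ for $K=(\mathbf 1_{A\times B}-\mathbf 1_{B\times A})/(|A||B|)$. On $A\times B$ we have $J_{xy}\geq C^{-1}\ell^{-d-\alpha}$, so Lemma~\ref{lem:current} yields $\|\xi\|_2\leq C\ell^{-\nu}$. In the identity
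\[
\bar m\,u_A=\bar m\,u_B+\xi-u_A(w_B-\bar m)+u_B(w_A-\bar m)
\]
the factors of each product commute. By \eqref{eq:blocks} and \eqref{eq:doubling} we get, with $C_1=C/m_0$,
\begin{align}\label{eq:recursion}
a(\ell)\leq a(2\ell)+C_1\ell^{-\nu}+C_1a(2\ell)^{3/2}.
\end{align}
Set $\theta=\frac12(1-2^{-\nu})$, $M=\max\{C_0,C_1/\theta\}$ and $a_0=(\theta/C_1)^2$. Suppose that $M\ell^{-\nu}\leq a_0$ and $a(2\ell)\leq M(2\ell)^{-\nu}$. Then \eqref{eq:recursion} gives
\[
a(\ell)\leq M\ell^{-\nu}(2^{-\nu}+\theta+\theta)=M\ell^{-\nu}.
\]
By downward induction, $a(\ell)\leq M\ell^{-\nu}$ whenever $M\ell^{-\nu}\leq a_0$. For the remaining $\ell$ we use $a(\ell)\leq s\leq(s/a_0)M\ell^{-\nu}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:order}}

The operators $s^2-\bS_x\cdot\bS_y$, $x\ne y$, and $s-S^3_x$ are non-negative and vanish on the fully polarized state. We compare with this state in the Gibbs variational principle. The entropy is at most $L^d\log(2s+1)$, so translation invariance gives, for $x\neq0$,
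\begin{align}\label{eq:energy}
\tfrac12J_{0x}\big(s^2-\la\bS_0\cdot\bS_x\ra\big)+h(s-\bar m)\leq\beta^{-1}\log(2s+1).
\end{align}
Take $\beta_0=1$ and $m_0=s/2$. For large $\beta$ choose a power of two $\ell\geq2$ comparable to $\beta^{1/(2d)}$. Let $L\geq3\ell$ and $(3/L)^\alpha\leq h\leq1$, and suppose that $\bar m\geq s/2$. By Proposition~\ref{prop:apriori} and $G\geq0$, there is $x\neq0$ with $|x|_\infty<\ell$ and $G(x)\leq2a(\ell)^2\leq C\ell^{-2\nu}$. Lemma~\ref{lem:corr}(c) and \eqref{eq:energy} show that
\[
s^2-C\beta^{-1}\ell^{d+\alpha}\leq\la\bS_0\cdot\bS_x\ra\leq\bar m^2+C\ell^{-2\nu}.
\]
Thus $\bar m\geq s/2$ implies $\bar m^2\geq s^2-C\beta^{-\nu/d}$, and hence $\bar m\geq3s/4$ if $\beta$ is large. For $h=1$ we have $\bar m\geq s/2$ by \eqref{eq:energy}. Since $\bar m$ is continuous in $h$, the improved bound holds for all $h\in[(3/L)^\alpha,1]$. Letting $L\to\infty$ and then $h\downarrow0$, we obtain $m(\beta)^2\geq s^2-C\beta^{-\nu/d}$. \qed

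\section{Spin-wave dynamics}\label{sec:dyn}

From now on $\beta$ and a plus state $\omega$ with $m>0$ are fixed. The norms $\|\cdot\|_2$ and $\|\cdot\|_4$ refer to $\omega$, and constants may depend on $\beta$ and $m$. Note that $\frac{d+\alpha}2=d-\nu$.

\subsection{Estimates in infinite volume}

We use the following standard fact \cite[Theorem 6.2.4]{BR97}. For a bounded translation-invariant interaction with summable two-body terms and no higher ones, the derivation $X\mapsto\dot X=i[H,X]$ on local observables is closable, and its closure generates a strongly continuous automorphism group $\tau_t$ of the quasi-local algebra. In our case
\begin{align}\label{eq:LL}
\dot\bS_x=\sum_{y\neq x}J(x-y)\,\bS_x\times\bS_y .
\end{align}
In particular, linear combinations of spins with summable coefficients lie in the domain of the generator. For local $X$ we have $i[H_{L,h},X]\to\dot X$ in operator norm as $L\to\infty$ and $h\to0$. Hence $\omega(\dot X)=0$, and $\omega$ is invariant under $\tau_t$.

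For functions on $\R^d$ we introduce the norm
\[
|f|_*=\sup_x\,(1+|x|)^{d-\nu/2}|f(x)|.
\]

\begin{lemma}\label{lem:infinite}
Let $K\in\ell^1(\Z^d\times\Z^d)$ be real and antisymmetric, let $Q$ be a cube of any side $\ell$, and let $f$ be real with $f(\eps\,\cdot)\in\ell^1(\Z^d)$, where $0<\eps\leq1$. Then
\begin{gather}
\|I[K]\|_2^2\leq C\sum_{x\neq y}K_{xy}^2|x-y|^{d+\alpha},\label{eq:current}\\
\|S^1(Q)\|_4\leq C\ell^{d-\nu},\qquad\|w_Q-m\|_4\leq C\ell^{-\nu/2},\label{eq:lln}\\
\|\Phi^a_\eps(f)\|_4\leq C|f|_*\qquad(a=1,2).\label{eq:field}
\end{gather}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:current} and $J_{xy}\geq J(x-y)$ give \eqref{eq:current} for finitely supported $K$. The general case follows by approximation in operator norm.

Along the sequences that define $\omega$, the assumptions of Proposition~\ref{prop:apriori} eventually hold with $m_0=m/2$. So its conclusion, \eqref{eq:blocks} and Lemma~\ref{lem:corr}(a) are valid for $\omega$. By Lemma~\ref{lem:corr}(a), the second and fourth moments of $\sum F(x)S^1_x$ do not decrease when $F$ is replaced by a majorant of $|F|$. Every cube lies in a cube whose side is a power of two and at most twice as large. This proves \eqref{eq:lln}.

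For \eqref{eq:field} we may assume that $a=1$ and that $f$ has bounded support. We majorize $|f|$ by a finite sum $C|f|_*\sum_{j\geq0}2^{-j(d-\nu/2)}\mathbf 1_{[-2^j,2^j]^d}$. Then \eqref{eq:lln} gives $\|\Phi^1_\eps(f)\|_4\leq C|f|_*\sum_j2^{-j\nu/2}$.
\end{proof}

\subsection{Passage to the limit}

For $g\in\cS$ put $[g]=\sup_x(1+|x|)^{d+1}\big(|g|+|\nabla g|+|\nabla^2g|\big)(x)$. The next proposition closes the equation of motion. Its proof follows the splitting of the jumps in \cite[Section 2]{KPZ19}. No average over time is taken, and this is why no ergodic property of $\tau_t$ is needed.

\begin{proposition}\label{prop:replace}
There are $\gamma,\eps_0>0$, depending only on $d,\alpha,\kappa$, such that for $g\in\cS$ and $0<\eps\leq\eps_0$
\begin{align*}
\big\|\eps^{-\alpha}\dot\Phi^2_\eps(g)+m\Phi^1_\eps(\cL g)\big\|_2
+\big\|\eps^{-\alpha}\dot\Phi^1_\eps(g)-m\Phi^2_\eps(\cL g)\big\|_2\leq C\eps^\gamma[g].
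\end{align*}
\end{proposition}

\begin{proof}
The two terms are equal, by the rotation by $\pi/2$ about the third axis. We estimate the first one, and we may assume that $g$ is real with $[g]\leq1$. Note that $\cL g=O(|x|^{-d-\alpha})$, so that $\Phi^1_\eps(\cL g)$ is a bounded operator. By \eqref{eq:LL},
\[
\eps^{-\alpha}\dot\Phi^2_\eps(g)=-\eps^\nu I[K^g],\qquad K^g_{xy}=J(x-y)\big(g(\eps x)-g(\eps y)\big).
\]
For an antisymmetric function $k$ on $\R^d\times\R^d$ we write
\[
I_\eps(k)=\eps^{2d-\nu}\sum_{x,y}k(\eps x,\eps y)S^1_xS^3_y,\qquad Dk(x)=\int k(x,y)\,dy .
\]
In this notation \eqref{eq:current} reads
\begin{align}\label{eq:scaled}
\|I_\eps(k)\|_2^2\leq C\eps^{2d}\sum_{x,y\in\eps\Z^d}k(x,y)^2|x-y|^{d+\alpha}.
\end{align}

\emph{Step 1: Very short and very long jumps.} Let $0<\delta\leq\frac12$. Choose an even function $\chi:\R^d\to[0,1]$ with Lipschitz constant at most $C/\delta$, which equals $1$ for $2\delta\leq|z|\leq1/\delta$ and vanishes for $|z|\leq\delta$ and for $|z|\geq2/\delta$. Set
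\[
k(x,y)=\chi(x-y)\,\frac{g(x)-g(y)}{|x-y|^{d+\alpha}} .
\]
For $z\in\Z^d\setminus\{0\}$ we have
\begin{gather*}
\eps^d\sum_x\big(g(\eps x+\eps z)-g(\eps x)\big)^2\leq C\min\{1,\eps^2|z|^2\},\\
\big|J(z)-\chi(\eps z)|z|^{-d-\alpha}\big|\leq C|z|^{-d-\alpha}\big(1-\chi(\eps z)+(\eps/\delta)^\kappa\big).
\end{gather*}
Therefore \eqref{eq:current} yields
\begin{align}
\|\eps^\nu I[K^g]-I_\eps(k)\|_2^2
&\leq C\eps^{-\alpha}\sum_{z\neq0}\frac{\min\{1,\eps^2|z|^2\}}{|z|^{d+\alpha}}\big(1-\chi(\eps z)+(\eps/\delta)^\kappa\big)^2\notag\\
&\leq C\big(\delta^{2-\alpha}+\delta^\alpha+(\eps/\delta)^{2\kappa}\big).\label{eq:step1a}
\end{align}
It is here that $\alpha<2$ is needed.

Next we compare $Dk$ with $\cL g$. By Taylor's formula and the evenness of $\chi$, the region $|x-y|\leq2\delta$ contributes at most $C\delta^{2-\alpha}(1+|x|)^{-d-1}$ to $|\cL g-Dk|(x)$. The region $|x-y|\geq1/\delta$ contributes at most
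\[
C\delta^\alpha|g(x)|+C\delta^\alpha\int|g(y)|(1+|x-y|)^{-d}dy\leq C\delta^\alpha(1+|x|)^{-d}.
\]
By \eqref{eq:field} we obtain
\begin{align}\label{eq:step1b}
\|\Phi^1_\eps(\cL g)-\Phi^1_\eps(Dk)\|_2\leq C(\delta^{2-\alpha}+\delta^\alpha).
\end{align}

\emph{Step 2: Reduction to blocks.} Let $\ell$ be a positive integer with $\eta=\eps\ell\leq1$. Tile $\R^d$ by the cubes $A=x_A+[0,\eta)^d$, $x_A\in\eta\Z^d$. Let $\tilde k$ be equal to $c_{AB}=k(x_A,x_B)$ on $A\times B$. Then $\tilde k$ is antisymmetric and $c_{AA}=0$.

In what follows $N$ denotes exponents that depend only on $d$. Both $k$ and $\tilde k$ vanish for $|x-y|>C/\delta$. In the complementary region $(1+|y|)^{-1}\leq C\delta^{-1}(1+|x|)^{-1}$, and so
\[
|k|+|\tilde k|+\eta^{-1}|k-\tilde k|\leq C\delta^{-N}(1+|x|)^{-d-1}.
\]
From \eqref{eq:scaled} and \eqref{eq:field} we conclude
\begin{align}\label{eq:step2}
\|I_\eps(k)-I_\eps(\tilde k)\|_2+\|\Phi^1_\eps(Dk)-\Phi^1_\eps(D\tilde k)\|_2\leq C\delta^{-N}\eta .
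\end{align}
We also have $\eta^{2d}\sum_{A,B}|c_{AB}|\leq C\delta^{-N}$.

\emph{Step 3: Averaging of the coefficient.} Let $B'=\eps^{-1}B\cap\Z^d$, which is a lattice cube of side $\ell$. Then
\[
I_\eps(\tilde k)-m\Phi^1_\eps(D\tilde k)=\eta^d\sum_{A\neq B}c_{AB}\,\Phi^1_\eps(\mathbf 1_A)\,(w_{B'}-m).
\]
The last two factors commute, because $A$ and $B$ are disjoint. By \eqref{eq:lln} their $\|\cdot\|_4$-norms are at most $C\eta^{d-\nu}\leq C$ and $C\ell^{-\nu/2}$, respectively. Hence
\begin{align}\label{eq:step3}
\|I_\eps(\tilde k)-m\Phi^1_\eps(D\tilde k)\|_2\leq C\delta^{-N}\eta^{-d}\ell^{-\nu/2}.
\end{align}

Finally, take $\ell=\lceil\eps^{-1+\nu/(8d)}\rceil$. Since $\nu<d/2$, we get
\[
\eta\leq2\eps^{\nu/(8d)},\qquad\eta^{-d}\ell^{-\nu/2}\leq\eps^{\nu/4}.
\]
Take $\delta=\eps^b$ with $b=b(d,\alpha)>0$ small. Then the right-hand sides of \eqref{eq:step1a}--\eqref{eq:step3} are bounded by $C$ times a positive power of $\eps$. The conditions $\eta\leq1$ and $\delta\leq\frac12$ hold for $\eps\leq\eps_0$.
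\end{proof}

\subsection{Proof of Theorem~\ref{theo:dyn}}

By Proposition~\ref{prop:replace}, the remainder $R_\eps(g)=\eps^{-\alpha}\dot\Psi_\eps(g)+im\Psi_\eps(\cL g)$ satisfies $\|R_\eps(g)\|_2\leq C\eps^\gamma[g]$.

Let $f_t=e^{-itm\cL}f$. Since $\hat f$ vanishes near the origin, $t\mapsto f_t$ is a smooth curve in $\cS$. Integrating by parts $d+1$ times in the Fourier integral, we find $[f_t]\leq C(1+|t|)^{d+1}$. The map $u\mapsto\tau_{u\eps^{-\alpha}}(\Psi_\eps(f_{t-u}))$ is continuously differentiable in operator norm, with derivative $\tau_{u\eps^{-\alpha}}(R_\eps(f_{t-u}))$. Thus
\[
\tau_{t\eps^{-\alpha}}(\Psi_\eps(f))-\Psi_\eps(f_t)=\int_0^t\tau_{u\eps^{-\alpha}}\big(R_\eps(f_{t-u})\big)\,du .
\]
The dynamics preserves $\omega$, and therefore it preserves $\|\cdot\|_2$. This gives \eqref{eq:dyn}. \qed

\section{Gaussian fluctuations}\label{sec:gauss}

We derive a differential equation for the characteristic function, in the manner of Stein's method. It rests on Proposition~\ref{prop:replace} and on the following form of the equilibrium condition.

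\subsection{Integration by parts}

\begin{lemma}\label{lem:ibp}
Let $X,Y$ be real linear combinations of spin components with summable coefficients, and let $U$ be quasi-local with $\|U\|_\infty\leq1$. Then
\[
\big|\omega(i[U,X])-\beta\,\omega(UY)\big|\leq\beta\|\dot X-Y\|_2+\beta^2\|\dot Y\|_2 .
\]
\end{lemma}

\begin{proof}
By approximation in operator norm we may assume that $X,Y,U$ are local. It then suffices to prove the inequality on the torus, with $\dot X=i[H_{L,h},X]$. By \eqref{eq:logmean},
\[
\la i[U,X]\ra=i\sum_{j,k}(p_j-p_k)U_{jk}X_{kj}=\beta\sum_{j,k}\Lambda_{jk}U_{jk}\dot X_{kj}.
\]
Consequently,
\[
\la i[U,X]\ra-\beta\la UY\ra=\beta\sum_{j,k}\Lambda_{jk}U_{jk}(\dot X-Y)_{kj}+\beta\sum_{j,k}(\Lambda_{jk}-p_j)U_{jk}Y_{kj}.
\]
Again by \eqref{eq:logmean} we have $|\Lambda_{jk}-p_j||Y_{kj}|\leq\beta\Lambda_{jk}|\dot Y_{kj}|$ and $\sum\Lambda_{jk}|U_{jk}|^2\leq1$. For self-adjoint $Z$ we also have $\sum\Lambda_{jk}|Z_{kj}|^2\leq\la Z^2\ra$. The Cauchy--Schwarz inequality completes the proof.
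\end{proof}

\subsection{Proof of Theorem~\ref{theo:gauss}}

\emph{Test functions in $\cS_0$.} Let $f_1,f_2\in\cS_0$ be real and put $g_a=(m\cL)^{-1}f_a\in\cS_0$. Define
\[
Y=\Phi^1_\eps(f_1)+\Phi^2_\eps(f_2),\qquad X=\eps^{-\alpha}\big(\Phi^1_\eps(g_2)-\Phi^2_\eps(g_1)\big),\qquad\varphi_\eps(t)=\omega(e^{itY}).
\]
Proposition~\ref{prop:replace} and \eqref{eq:field} give $\|\dot X-Y\|_2\to0$ and $\|\dot Y\|_2\leq C\eps^\alpha$. By the commutation relations,
\[
i[Y,X]=V:=\eps^d\sum_x(f_1g_1+f_2g_2)(\eps x)\,S^3_x,\qquad\|[Y,V]\|_\infty\leq C\eps^{d-\nu}.
\]
Let $v=m\int(f_1g_1+f_2g_2)\,dx=\sum_a(f_a,\cL^{-1}f_a)$. If we freeze $f_1g_1+f_2g_2$ on lattice cubes of side $\lceil\eps^{-1/2}\rceil$, then $V$ changes by $o(1)$ in operator norm. So \eqref{eq:lln} yields $\|V-v\|_2\to0$.

Now take $U=e^{itY}$ with $0\leq t\leq1$. Taylor's formula gives $UXU^{-1}=X+tV+O(\eps^{d-\nu})$ in operator norm. Hence, uniformly in $t$,
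\[
\omega(i[U,X])=i\,\omega\big((UXU^{-1}-X)U\big)=itv\,\varphi_\eps(t)+o(1).
\]
On the other hand, $\omega(UY)=-i\varphi_\eps'(t)$. Lemma~\ref{lem:ibp} now shows that $\beta\varphi_\eps'(t)+tv\varphi_\eps(t)\to0$ uniformly on $[0,1]$. As $\varphi_\eps(0)=1$, we obtain $\varphi_\eps(1)\to e^{-v/(2\beta)}$. This is \eqref{eq:gauss}.

\emph{General test functions.} Let $\chi_0\in C_0^\infty(\R^d)$ be real, even and equal to $1$ near the origin. For real $f\in\cS$ and $R\geq1$ define $f^R$ by $\widehat{f^R}(k)=\chi_0(Rk)\hat f(k)$. Then $f-f^R\in\cS_0$ and
\[
|f^R(x)|\leq CR^{-d}(1+|x|/R)^{-d},\qquad\text{so that}\qquad|f^R|_*\leq CR^{-\nu/2}.
\]
Split $Y=Y'+Y''$, where $Y'$ is built from the $f_a-f_a^R$ and $Y''$ from the $f_a^R$. For fixed $R$ we have
\[
\|e^{iY}-e^{iY'}e^{iY''}\|_\infty\leq\tfrac12\|[Y',Y'']\|_\infty=O(\eps^\alpha).
\]
By \eqref{eq:field},
\[
\big|\omega(e^{iY'}e^{iY''})-\omega(e^{iY'})\big|\leq\|Y''\|_2\leq CR^{-\nu/2}.
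\]
We let $\eps\to0$ and then $R\to\infty$. Since $|k|^{-\alpha}$ is locally integrable, the variances converge, and \eqref{eq:gauss} follows.

\emph{The structure factor.} For real $f\in\cS$ the fourth moments of $\Phi^1_\eps(f)$ are bounded, by \eqref{eq:field}. So \eqref{eq:gauss} implies convergence of the second moments. By polarization,
\[
\omega\big(\Phi^1_\eps(\bar f)\Phi^1_\eps(g)\big)\to\frac1\beta\int\bar f\,\cL^{-1}g\,dx\qquad(f,g\in\cS).
\]
In the $S^3$-basis the Gibbs density matrices and the operators $S^-_xS^+_y$ are real. Together with rotation invariance this gives $\omega(S^-_xS^+_y)=2\omega(S^1_xS^1_y)$ for $x\neq y$. The terms with $x=y$ contribute $O(\eps^\alpha)$. Therefore
\[
\omega\big(\Psi_\eps(f)^*\Psi_\eps(g)\big)\to\frac2\beta\int\bar f\,\cL^{-1}g\,dx .
\]
We apply this with $g=e^{-itm\cL}f$. Theorem~\ref{theo:dyn} and the Cauchy--Schwarz inequality then give \eqref{eq:structure}. \qed

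\end{document}
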